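\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}

\title{Singular Brascamp-Lieb forms without cubical structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a linear algebraic condition under which a singular Brascamp-Lieb form with arbitrary linear maps is bounded independently of the number of scales. It asks that each frequency of the kernel be separated by some partition of the functions into two groups. No symmetry or general position is assumed, and the local estimate does not need H\"older scaling. As a consequence, we determine for every conformal hypergraph exactly which kernel projections give a locally bounded form. The proof is an induction on the number of functions.
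\end{abstract}

\maketitle

\section{Introduction}

A singular Brascamp-Lieb form is an expression
\begin{equation}\label{form}
\Lambda=p.v.\int_{\R^m}\prod_{j\in I}F_j(\Pi_jx)\,K(\Pi x)\,dx,
\end{equation}
where $I$ is a set of $n$ indices, $\Pi_j$ and $\Pi$ are linear surjections, and $K$ is a Calder\'on-Zygmund kernel. The surjections are called the datum. When $K$ is a Dirac measure, a dimension condition on the datum decides boundedness. The survey \cite{DT19} points out that nothing comparable is known for general $K$.

Existing bounds concern data with a special structure: general position \cite{MTT,DPT}, three functions \cite{BDL,OAI1,LLWW}, or the reflection symmetries of a cube \cite{DT20,DST}. The aim of this paper is a sufficient condition that can be tested on any datum. It shows in particular that the symmetries of the cube are not the reason why cubical forms are bounded.

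We write $B=\ker\Pi$ and $S=B^\perp$, and assume $k=\dim S\ge1$. After a linear change of variables in $K$, we may take $\Pi$ to be the orthogonal projection onto $S$. For $J\subseteq I$ let
$$f_J=\prod_{j\in J}F_j\circ\Pi_j,\qquad V_J=\bigcap_{j\in J}\ker\Pi_j,\qquad U_J=S\cap V_J^\perp=(B+V_J)^\perp,$$
with $V_\emptyset=\R^m$. Note that $U_J$ increases with $J$. Throughout, the $F_j$ are real-valued, smooth and compactly supported, and $V_I=\{0\}$. Thus $f_I$ has compact support and $U_I=S$.

We use the Fourier transform $\widehat\mu(\theta)=\int e^{-i\theta\cdot x}d\mu(x)$. By a Calder\'on-Zygmund kernel we mean a distribution on $S$ whose Fourier transform is a function with
$$|\partial^\alpha\widehat K(\theta)|\le|\theta|^{-|\alpha|},\qquad \theta\ne0,\quad|\alpha|\le m+2.$$
The meaning of \eqref{form} is $\Lambda=(2\pi)^{-k}\int_S\widehat{f_I}(-\theta)\widehat K(\theta)\,d\theta$.

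A frequency $\theta\in S$ lies outside $U_J$ exactly if there is a direction along which all functions $F_j\circ\Pi_j$ with $j\in J$ are constant and $e^{i\theta\cdot x}$ is not. We call $J\subseteq I$ \emph{separable} if for every $\theta\in U_J\setminus\{0\}$ there is a partition $J=J_1\cup J_2$ with
\begin{equation}\label{sep}
\theta\notin U_{J_1}\quad\text{and}\quad\theta\notin U_{J_2}.
\end{equation}
The partition may depend on $\theta$. Subsets of a separable set are separable, as one sees by intersecting the partition with the subset. The datum is called separable if $I$ is separable.

The datum is \emph{transversal} if $U_{\{j\}}=\{0\}$ for all $j$. Equivalently, all singletons are separable, or each $\Pi_j$ is surjective when restricted to $B$. The datum is of \emph{H\"older type} if each of these restrictions is bijective.

Let $P$ be the finite set of tuples $(p_j)_{j\in I}$ of powers of two with $\sum_j1/p_j=1$. Our main result is the following.

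\begin{theorem}\label{main}
For every separable datum there is a constant $C$ such that the following holds for all Calder\'on-Zygmund kernels $K$.

If each $F_j$ is supported in the unit ball, then
\begin{equation}\label{local}
|\Lambda|\le C\prod_{j\in I}\|F_j\|_{2^{n-1}}.
\end{equation}
If the datum is of H\"older type, then for functions with arbitrary compact supports
\begin{equation}\label{global}
|\Lambda|\le C\max_{p\in P}\prod_{j\in I}\|F_j\|_{p_j}.
\end{equation}
\end{theorem}

Estimate \eqref{local} imposes no relation on the dimensions. It therefore applies to data with non-H\"older scaling, a direction suggested in the introduction of \cite{DST}.

For a large class of projections the condition is also necessary. Write $\R^m$ as an orthogonal sum of subspaces $E_a$, indexed by the vertices of a hypergraph with edges $(e_j)_{j\in I}$, and let $\Pi_j$ be the projection onto $\bigoplus_{a\in e_j}E_a$. The hypergraph is \emph{conformal} if every vertex lies in an edge, and a set of vertices lies in an edge as soon as each pair from the set does.

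\begin{theorem}\label{conformal}
Let the $\Pi_j$ come from a conformal hypergraph and let $\Pi$ be arbitrary. The following are equivalent.
\begin{enumerate}
\item The datum is transversal.
\item Estimate \eqref{local} holds for all Calder\'on-Zygmund kernels and all $F_j$ supported in the unit ball.
\item For every Calder\'on-Zygmund kernel there is a constant $C$ with $|\Lambda|\le C\prod_j\|F_j\|_\infty$ for all $F_j$ supported in the unit ball.
\end{enumerate}
\end{theorem}

Examples of conformal hypergraphs are graphs without triangles, complete multipartite hypergraphs with parts of any size, and the facets of the barycentric subdivision of any simplicial complex. The cubical structure of \cite{DT20,DST} is the complete multipartite case in which each part has two vertices. For a different example, place a variable at each of the twelve vertices of the icosahedron, a function on each of its twenty faces, and let $\Pi$ be a generic projection of rank nine.

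A hypergraph without isolated vertices that is not conformal has a set of $h\ge3$ vertices that lies in no edge, while all its proper subsets do. This is the pattern of the simplex Hilbert form with $h$ functions. So Theorem \ref{conformal} treats all such hypergraphs from which this pattern is absent.

Dyadic results with kernels singular along the diagonal are known for bipartite graphs \cite{K11,KT} and for unions of complete multipartite hypergraphs \cite{St}. We do not know of an earlier result for general conformal hypergraphs.

The maximum in \eqref{global} reduces to one term when the partitions can be balanced.

\begin{theorem}\label{balanced}
Let the datum be of H\"older type and let $1<p_j<\infty$ with $\sum_j1/p_j=1$. Assume there is a collection $\mathcal J$ of subsets of $I$, containing $I$, such that for every $J\in\mathcal J$ and every $\theta\in U_J\setminus\{0\}$ there is a partition of $J$ into $J_1,J_2\in\mathcal J$ with \eqref{sep} and
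$$\sum_{j\in J_1}\frac1{p_j}=\sum_{j\in J_2}\frac1{p_j}.$$
Then $|\Lambda|\le C\prod_j\|F_j\|_{p_j}$ for all Calder\'on-Zygmund kernels.
\end{theorem}

In Section \ref{S:balanced} we recover from this the main estimate of \cite{DT20}. We also check there that, for an even number of functions of one variable in general position, separability holds under the same dimension condition as in the theorem of Muscalu, Tao and Thiele \cite{MTT}. Their proof uses time-frequency analysis and gives a much larger range of exponents.

Theorem \ref{main} is deduced from an estimate for all transversal data. For such a datum let $c(J)$ be the least number of indices that must be deleted from $J$ to leave a separable set, and put
$$\beta(J)=1-2^{-c(J)}.$$

\begin{theorem}\label{growth}
For every transversal datum there is a constant $C$ such that the following holds. Let $N\ge1$, and let $K$ be a Calder\'on-Zygmund kernel such that $\widehat K$ is supported in an annulus $\delta\le|\theta|\le2^N\delta$. Assume that the datum is of H\"older type, or that each $F_j$ is supported in the unit ball. Then
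$$|\Lambda|\le CN^{\beta(I)}\max_{p\in P}\prod_{j\in I}\|F_j\|_{p_j}.$$
\end{theorem}

For the simplex Hilbert form with $n$ functions one has $c(I)=n-2$, and the exponent is that of Durcik, Kova\v c and Thiele \cite{DKT}. In general the exponent depends only on $c(I)$ and not on $n$.

Alternating the Cauchy-Schwarz inequality with a telescoping identity is a method of Kova\v c \cite{K12}. Its version with Gaussians is due to Durcik \cite{D15}. Our use of positivity, and the decomposition of the remainder into cones at all larger scales, follow \cite{DT20,DST}. Separability is modelled on the Cauchy-Schwarz complexity of Green and Tao \cite{GT}, and corresponds to complexity zero.

What is new is the organization of the induction. In \cite{DT20,DST}, each step returns a cubical form with one more reflection symmetry. For general data no such class of forms is preserved. We let the steps accumulate multiplicative derivatives along arbitrary vectors, and prove bounds that are uniform in these vectors. The remainder in the telescoping identity then involves only frequencies in $U_J$, where $J$ is the set of functions still present. Hence the condition on the original datum allows the next step, and this step makes $J$ smaller.

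We also say what is not achieved. The central problem of the area, the simplex conjecture in \cite{DT19}, is not settled here. Its case of three functions was recently proved in \cite{OAI1} and extended in \cite{LLWW}. That datum is not separable, and neither is the datum of the trilinear Hilbert transform bounded in \cite{OAI2}. Our exponents are not optimal. We obtain a single H\"older inequality only under the assumptions of Theorem \ref{balanced}, and for cubes we do not recover the open range of \cite{DST}.

Section \ref{S:main} derives Theorems \ref{main} and \ref{conformal} from Theorem \ref{growth}. Section \ref{S:growth} reduces Theorem \ref{growth} to Proposition \ref{induction}, which is proved in Section \ref{S:induction}. Section \ref{S:balanced} contains the proof of Theorem \ref{balanced} and the two examples mentioned above.

\section{Proof of Theorems \ref{main} and \ref{conformal}}\label{S:main}

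Fix for the rest of the paper a smooth function $\varphi$ on $\R^m$ that equals $1$ for $|\theta|\le1/2$ and vanishes for $|\theta|\ge1$.

Let the datum be separable, so that it is transversal and $\beta(I)=0$. The multipliers $\widehat K(\theta)(\varphi(2^{-N}\theta)-\varphi(2^N\theta))$ satisfy the symbol estimates up to a constant independent of $N$. Theorem \ref{growth} and dominated convergence give \eqref{global}, both for data of H\"older type and for functions supported in the unit ball.

If the reciprocals of at least two powers of two add up to one, the largest of these powers occurs at least twice. Merging two such terms and using induction on $n$, we see that $p_j\le2^{n-1}$ for all $p\in P$. H\"older's inequality on the unit ball now gives \eqref{local}, and Theorem \ref{main} follows.

We turn to Theorem \ref{conformal}. Assume (1) and let $\theta\in S\setminus\{0\}$. By transversality, the set of vertices $a$ at which the component $\theta_a$ is nonzero lies in no edge. By conformality, this set has two vertices $a,b$ that lie in no common edge. Let $J_1$ consist of the indices of the edges that avoid $a$, and let $J_2=I\setminus J_1$. Then $E_a\subseteq V_{J_1}$ and $E_b\subseteq V_{J_2}$, which gives \eqref{sep}. So the datum is separable and (2) holds. Clearly (2) implies (3).

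That (3) implies (1) is known, see \cite{DT19}. We include the argument. Suppose $\theta=\Pi_{j_0}^T\xi$ is a nonzero element of $S$. Let $K$ be a small positive multiple of $p.v.\,(\theta\cdot s)|s|^{-k-1}$. Take bump functions $F_j$ on the unit balls with $0\le F_j\le1$ and $F_j(0)=1$, and multiply $F_{j_0}(y)$ by $\tanh(\xi\cdot y/\varepsilon)$. Since $\theta$ is orthogonal to $B$, the form is a positive multiple of
$$\int_S\Phi(s)\tanh(\theta\cdot s/\varepsilon)\,\frac{\theta\cdot s}{|s|^{k+1}}\,ds,$$
where $\Phi\ge0$ is continuous, independent of $\varepsilon$, and positive at the origin. By monotone convergence the integral tends to infinity as $\varepsilon\to0$. Hence (3) fails.

\section{Proof of Theorem \ref{growth}}\label{S:growth}

We deduce the theorem from Proposition \ref{induction} below and two lemmas placed at the end of the section. The datum is now transversal. Constants $C$ may change from line to line and depend only on the datum and on the integer $r$ introduced below.

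We handle the two alternatives in the theorem together.
\begin{itemize}
\item In the \emph{global case} the datum is of H\"older type. We put $\kappa=0$, $\chi=1$ and $B_0=B$.
\item In the \emph{local case} the $F_j$ are supported in the unit ball. Then $f_I$ is supported in a ball about the origin whose radius depends only on the datum. We put $\kappa=1$ and fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ that equals $1$ on the intersection of $B$ with this ball. We let $B_0\subseteq B$ be a ball containing the $1$-neighborhood of the support of $\chi$.
\end{itemize}
For a function $G$ and a finite complex measure $\mu$ on $\R^m$, define
$$[G,\mu]=\int_B\chi(y)\int_{\R^m}G(y+z)\,d\mu(z)\,dy,\qquad \|G\|_*=\sup_{z\in\R^m}\int_{B_0}|G(y+z)|\,dy.$$
Then $|[G,\mu]|\le\|G\|_*\|\mu\|$. A compact interval $T\subset(0,\infty)$ is called $N$-\emph{admissible} if $\int_Tdt/t\le N$ and, in the local case, $T\subset(0,1]$.

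For nonempty $J\subseteq I$ and $r\ge0$ let
$$\N(J,r)=\max\Big(\prod_{j\in J}\|F_j\|_{p_j}\Big)^{2^r},$$
the maximum being over the nonempty finite set of tuples of powers of two with $\sum_{j\in J}1/p_j=2^{-r}$. By concatenating tuples, we have for every partition $J=J_1\cup J_2$ into nonempty sets
\begin{equation}\label{submult}
\N(J_1,r+1)^{1/2}\,\N(J_2,r+1)^{1/2}\le\N(J,r).
\end{equation}

Let $g_t$ be the centered Gaussian probability density on $\R$ with variance $t^2$, and put $h_t=t\,g_t'$. Let $\Gamma_t$ be the product of $m$ copies of $g_t$, viewed as a measure on $\R^m$. We have
\begin{equation}\label{heat}
t\partial_tg_t=t^2g_t'',\qquad t\partial_t\Gamma_t=t^2\Delta\Gamma_t,\qquad \widehat{h_t}(\eta)=it\eta\,e^{-t^2\eta^2/2}.
\end{equation}

Given vectors $v=(v_1,\dots,v_r)$ in $\R^m$ and $\tau=(\tau_i^0,\tau_i^1)_{1\le i\le r}\in\R^{2r}$, define the multiplicative derivative
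$$f^v_{J,\tau}(z)=\prod_{\omega\in\{0,1\}^r}f_J\Big(z+\sum_{i=1}^r\tau_i^{\omega_i}v_i\Big).$$
This function is invariant under translations by $V_J$, and $f^v_{J,\tau}=f^v_{J_1,\tau}f^v_{J_2,\tau}$ for every partition of $J$. Put
$$d\nu_t(\tau)=\prod_{i=1}^rg_t(\tau_i^0)g_t(\tau_i^1)\,d\tau,\qquad A_t^{J,v}=\int f^v_{J,\tau}\,d\nu_t(\tau).$$
For $r=0$ this means $A_t^{J,v}=f_J$.

For $1\le i\le r$, let $D_{t,i}^{J,v}$ be defined like $A_t^{J,v}$, with $g_t(\tau_i^0)g_t(\tau_i^1)$ replaced by $h_t(\tau_i^0)h_t(\tau_i^1)$. The integrals in $\tau_i^0$ and $\tau_i^1$ separate and are equal, so that
\begin{equation}\label{positive}
D_{t,i}^{J,v}\ge0.
\end{equation}
Explicitly, for a list $(v,u)$ of $r+1$ vectors,
\begin{equation}\label{square}
D^{J,(v,u)}_{t,r+1}(z)=\int\Big(\int_\R f^v_{J,\tau}(z+\sigma u)\,h_t(\sigma)\,d\sigma\Big)^2d\nu_t(\tau).
\end{equation}

Finally, let $\A(J)$ be the class of $C^{m+2}$ functions $a$ on $U_J$ that vanish for $|\theta|\le1/2$ and satisfy $|\partial^\alpha a(\theta)|\le e^{-|\theta|^2/3}$ for $|\alpha|\le m+2$.

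\begin{proposition}\label{induction}
Let $J\subseteq I$ be nonempty and $r\ge0$. Let $v_1,\dots,v_r$ be any vectors of length at most one, let $N\ge1$, and let $T$ be $N$-admissible.

{\rm(a)} Let $\rho\ge1$, and let $a_t\in\A(J)$ for each $t\in T$. Then there are finite measures $\lambda_t$ on $\R^m$ with
\begin{equation}\label{lambda}
\widehat{\lambda_t}(\theta)=a_t(\rho t\theta)\quad(\theta\in U_J),\qquad\int(\rho t+|z|)\,d|\lambda_t|(z)\le C\rho t,
\end{equation}
such that
\begin{equation}\label{cone}
\int_T\big|[A^{J,v}_t,\lambda_t]\big|\,\frac{dt}t\le C\log(2\rho)\,N^{\beta(J)}\,\N(J,r).
\end{equation}

{\rm(b)} If $r\ge1$, then
\begin{equation}\label{energy}
\int_T[D_{t,r}^{J,v},\Gamma_t]\,\frac{dt}t\le CN^{\beta(J)}\,\N(J,r).
\end{equation}
\end{proposition}

The proof bounds the integrand of \eqref{cone} by a measurable function that does not depend on the $a_t$, so no measurability in $t$ needs to be assumed. It is essential that the vectors $v_i$ may be arbitrarily short and linearly dependent.

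We now prove Theorem \ref{growth}. Choose a smooth radial function $\psi$ on $S$, supported in $1/2\le|\theta|\le2$, with $\int_0^\infty\psi(t\theta)\,dt/t=1$ for $\theta\neq 0$. Let $K_t$ be the function on $S$ with Fourier transform $\widehat K(\theta)\psi(t\theta)$. We regard it as a measure on $\R^m$ carried by $S$. The symbol estimates give
$$|K_t(s)|\le Ct^{-k}(1+|s|/t)^{-m-2},$$
so $K_t$ is finite and its first absolute moment is at most $Ct$. By Fubini's theorem on the Fourier side and the choice of $\chi$,
$$\Lambda=\int_0^\infty[f_I,K_t]\,\frac{dt}t.$$
The integrand vanishes outside an interval of logarithmic length at most $3N$.

In the local case we have, by Lemma \ref{size} and the support of $f_I$,
$$|[f_I,K_t]|\le Ct^{-k}\|f_I\|_1\le Ct^{-k}\N(I,0).$$
This takes care of $t\ge1$. In both cases it remains to integrate over a $3N$-admissible interval $T$.

The functions $a_t(\theta)=\widehat K(\theta/t)\psi(\theta)$ lie in a fixed multiple of $\A(I)$. Apply Proposition \ref{induction}(a) with $J=I$, $r=0$ and $\rho=1$. The Fourier transforms of $K_t$ and $\lambda_t$ agree on $U_I=S$, so Lemmas \ref{size} and \ref{center} give
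$$|[f_I,K_t]-[f_I,\lambda_t]|\le C\kappa t\,\N(I,0).$$
Since $\kappa\int_Tdt\le1$, we obtain $|\Lambda|\le CN^{\beta(I)}\N(I,0)$. This is the assertion of Theorem \ref{growth}.

\begin{lemma}[Size of a product of translates]\label{size}
If $G$ is a product of $2^r$ translates of $f_J$, then $\|G\|_*\le C\N(J,r)$.
\end{lemma}

\begin{proof}
The restriction of $\Pi_j$ to $B$ is surjective. In the global case it is bijective, and in the local case $B_0$ is bounded. In either case
$$\int_{B_0}|F_j(\Pi_j(y+z))|^p\,dy\le C\|F_j\|_p^p$$
uniformly in $z$. Apply H\"older's inequality to the $2^r|J|$ factors of $G$, using any tuple with $\sum_{j\in J}1/p_j=2^{-r}$.
\end{proof}

By averaging, the same bound holds for $\|A_t^{J,v}\|_*$ and $\|D_{t,i}^{J,v}\|_*$.

\begin{lemma}[Only frequencies in $U_J$ matter]\label{center}
Let $G$ be continuous and invariant under translations by $V_J$, with $\|G\|_*<\infty$. Let $\mu$ be a finite measure with finite first absolute moment such that $\widehat\mu=0$ on $U_J$. Then
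$$|[G,\mu]|\le C\kappa\,\|G\|_*\int|z|\,d|\mu|(z).$$
\end{lemma}

\begin{proof}
Write $\delta_z$ for the unit mass at $z$. For $b\in B$ we have
$$|[G,\delta_{z+b}]-[G,\delta_z]|\le C\kappa|b|\,\|G\|_*.$$
In the global case this is translation invariance of the integral over $B$. In the local case it follows from the smoothness of $\chi$ if $|b|\le1$, and is trivial if $|b|>1$.

Let $Q$ be the orthogonal projection onto $U_J$. As $U_J^\perp=B+V_J$, there are linear maps $b:\R^m\to B$ and $w:\R^m\to V_J$ with $z=Qz+b(z)+w(z)$. By the invariance of $G$,
$$|[G,\delta_z]-[G,\delta_{Qz}]|\le C\kappa|z|\,\|G\|_*.$$
Integrate in $z$ against $\mu$. The image of $\mu$ under $Q$ has vanishing Fourier transform and is therefore zero. So $\int[G,\delta_{Qz}]\,d\mu(z)=0$, and the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{induction}}\label{S:induction}

We use induction on $|J|$, for all $r$ simultaneously. We first show that (b) for the nonempty proper subsets of $J$ implies (a) for $J$. We then show that (a) for $J$ implies (b) for $J$. If $U_J=\{0\}$, then (a) holds with $\lambda_t=0$. By transversality this covers $|J|=1$ and starts the induction.

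\subsection{Cauchy-Schwarz: Part (b) for smaller sets implies part (a)}\label{S:cs}

Let $U_J\ne\{0\}$ and assume first that $J$ is separable. For each unit vector $\theta\in U_J$ choose a partition with \eqref{sep}. Since $\theta\in U_J$, neither part equals $J$. Thus both parts are nonempty proper subsets of $J$, and both are separable. By \eqref{sep} there are vectors
$$u_1\in V_{J_2},\qquad u_2\in V_{J_1}$$
of length $1/2$ with $\theta\cdot u_1\ne0$ and $\theta\cdot u_2\ne0$. The last two conditions are open in $\theta$.

By compactness of the unit sphere of $U_J$, there is a finite smooth partition of unity on $U_J\setminus\{0\}$, homogeneous of degree zero, with the following property. To each of its members $\phi$ belong a partition $J=J_1\cup J_2$ and vectors $u_1,u_2$ as above such that
$$|\theta\cdot u_1|,\ |\theta\cdot u_2|\ge C^{-1}|\theta|$$
on the support of $\phi$. These choices depend only on the datum and on $J$. We construct the part of $\lambda_t$ that belongs to one $\phi$ and then add the parts.

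For $\theta\in U_J$ and $\theta'\in U_J^\perp$ define
$$\widehat W(\theta+\theta')=\frac{a_t(\theta)\phi(\theta)}{\widehat{h_1}(\theta\cdot u_1)\,\widehat{h_1}(\theta\cdot u_2)}\,e^{-|\theta'|^2}.$$
On the support of the numerator we have $|\theta|\ge1/2$. The Gaussians in the denominator contribute at most $e^{|\theta|^2/4}$, while $a_t$ and its derivatives decay like $e^{-|\theta|^2/3}$. Hence the derivatives of $\widehat W$ up to order $m+2$ have $L^1$ norm at most $C$, and
\begin{equation}\label{dominate}
|W(z)|\le C(1+|z|)^{-m-2}\le C\sum_{R\in\{1,2,4,\dots\}}R^{-2}\,\Gamma_R(z).
\end{equation}
For the second inequality, use the smallest $R$ with $|z|\le R$.

Put $s=\rho t$ and $W_s(z)=s^{-m}W(z/s)$. Define a measure $\lambda$ by
$$\int G\,d\lambda=\int_{\R^m}\int_{\R^2}G(z+\sigma_1u_1+\sigma_2u_2)\,h_s(\sigma_1)h_s(\sigma_2)\,d\sigma\;W_s(z)\,dz.$$
Its Fourier transform on $U_J$ is $a_t(s\theta)\phi(\theta)$. Let $\lambda_t$ be the sum of these measures over all $\phi$. Then \eqref{lambda} holds, the moment bound being a consequence of \eqref{dominate}.

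The function $f^v_{J_1,\tau}$ is constant along $u_2$, and $f^v_{J_2,\tau}$ is constant along $u_1$. So the integrals in $\sigma_1$ and $\sigma_2$ separate. With
$$H_{i,\tau}(z)=\int_\R f^v_{J_i,\tau}(z+\sigma u_i)\,h_s(\sigma)\,d\sigma,\qquad i=1,2,$$
we obtain
$$[A_t^{J,v},\lambda]=\int[H_{1,\tau}H_{2,\tau},W_s]\,d\nu_t(\tau).$$
By \eqref{dominate} and the Cauchy-Schwarz inequality,
\begin{equation}\label{aftercs}
|[A_t^{J,v},\lambda]|\le C\sum_RR^{-2}X_{1,R}(t)^{1/2}X_{2,R}(t)^{1/2},
\end{equation}
where
$$X_{i,R}(t)=\int[H_{i,\tau}^2,\Gamma_{Rs}]\,d\nu_t(\tau).$$

Three scales occur in $X_{i,R}(t)$, namely $t\le s\le Rs$. We absorb their ratios into the vectors. Put $t'=Rs=R\rho t$ and substitute $\tau=\tau'/(R\rho)$ and $\sigma=\sigma'/R$. Then $d\nu_t(\tau)=d\nu_{t'}(\tau')$ and $h_s(\sigma)\,d\sigma=h_{t'}(\sigma')\,d\sigma'$. Comparing with \eqref{square}, we find
$$X_{i,R}(t)=[D^{J_i,v'}_{t',r+1},\Gamma_{t'}],\qquad v'=\Big(\frac{v_1}{R\rho},\dots,\frac{v_r}{R\rho},\frac{u_i}R\Big).$$
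The vectors in $v'$ have length at most one and do not depend on $t$.

As $t$ runs through $T$, the variable $t'$ runs through $R\rho T$. In the global case this interval is $N$-admissible. In the local case its part in $(0,1]$ is $N$-admissible or empty. The rest has logarithmic length at most $\log(R\rho)$, and there we use Lemma \ref{size}. Thus (b) for $J_i$ gives
\begin{equation}\label{xbound}
\int_TX_{i,R}(t)\,\frac{dt}t\le C\log(2R\rho)\,N^{\beta(J_i)}\,\N(J_i,r+1).
\end{equation}
Here $\beta(J_1)=\beta(J_2)=0$. Integrate \eqref{aftercs} over $T$, apply Cauchy-Schwarz in $t$, and use \eqref{xbound} and \eqref{submult}. Since $\sum_RR^{-2}\log(2R\rho)\le C\log(2\rho)$, we obtain \eqref{cone}.

Now assume that $J$ is not separable. Choose $j\in J$ with $c(J\setminus\{j\})=c(J)-1$, and put $J_1=J\setminus\{j\}$ and $J_2=\{j\}$. By transversality, every unit vector $\theta\in U_J$ has $\theta\cdot u_1\ne0$ for some $u_1\in V_{J_2}$ of length $1/2$.

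Repeat the construction with the vector $u_1$ only. That is, omit the factor $\widehat{h_1}(\theta\cdot u_2)$ from $\widehat W$ and the integration in $\sigma_2$ from $\lambda$, and put $H_{2,\tau}=f^v_{J_2,\tau}$. Then \eqref{lambda} and \eqref{aftercs} hold as before, and so does \eqref{xbound} for $i=1$. The function $H_{2,\tau}^2$ is a product of $2^{r+1}$ translates of $f_{J_2}$. By Lemma \ref{size},
$$\int_TX_{2,R}(t)\,\frac{dt}t\le CN\,\N(J_2,r+1).$$
This gives \eqref{cone} with the exponent
$$\tfrac12(\beta(J_1)+1)=1-2^{-c(J_1)-1}=\beta(J).$$

\subsection{Telescoping: Part (a) implies part (b)}\label{S:telescoping}

Let $r\ge1$. We drop $J$ and $v$ from the notation $A_t$ and $D_{t,i}$. By \eqref{heat},
\begin{equation}\label{pair}
t\partial_t\big(g_t(\tau_i^0)g_t(\tau_i^1)\big)=t^2(\partial_{\tau_i^0}+\partial_{\tau_i^1})^2\big(g_t(\tau_i^0)g_t(\tau_i^1)\big)-2h_t(\tau_i^0)h_t(\tau_i^1).
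\end{equation}
The quantity $f^v_{J,\tau}(y+z)$ does not change if we add a number $\sigma$ to both $\tau_i^0$ and $\tau_i^1$ and subtract $\sigma v_i$ from $z$. Consequently, when it is integrated against a Schwartz function of $(z,\tau)$, the operator $\partial_{\tau_i^0}+\partial_{\tau_i^1}$ acting on that function may be replaced by the derivative $\partial_{v_i}$ in $z$.

Differentiating all the Gaussians in $[A_t,\Gamma_t]$ and using \eqref{pair}, we therefore obtain
\begin{equation}\label{telescope}
t\partial_t[A_t,\Gamma_t]=[A_t,\mu_t]-2\sum_{i=1}^r[D_{t,i},\Gamma_t],
\end{equation}
where
$$\mu_t=t^2\Big(\Delta+\sum_{i=1}^r\partial_{v_i}^2\Big)\Gamma_t.$$
We integrate \eqref{telescope} over $T$ against $dt/t$. The left-hand side gives two boundary terms, each at most $C\N(J,r)$ in absolute value by Lemma \ref{size}. All terms of the sum are nonnegative by \eqref{positive}. Hence
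\begin{equation}\label{reduced}
\int_T[D_{t,r},\Gamma_t]\,\frac{dt}t\le C\N(J,r)+\int_T|[A_t,\mu_t]|\,\frac{dt}t.
\end{equation}

We have $\widehat{\mu_t}(\theta)=\widehat{\mu_1}(t\theta)$ with
$$\widehat{\mu_1}(\theta)=-q(\theta)e^{-|\theta|^2/2},\qquad q(\theta)=|\theta|^2+\sum_{i=1}^r(\theta\cdot v_i)^2.$$
The coefficients of the quadratic form $q$ are bounded uniformly in the $v_i$. On $U_J$ define
$$a^{(0)}(\theta)=\widehat{\mu_1}(\theta)(1-\varphi(\theta)),$$
and for $l\ge1$
$$a^{(l)}(\theta)=4^l\,\widehat{\mu_1}(2^{-l}\theta)\big(\varphi(\theta/2)-\varphi(\theta)\big).$$
Since $4^l\widehat{\mu_1}(2^{-l}\theta)=-q(\theta)e^{-4^{-l}|\theta|^2/2}$, all $a^{(l)}$ lie in a fixed multiple of $\A(J)$. Moreover,
\begin{equation}\label{expansion}
\widehat{\mu_t}(\theta)=\sum_{l\ge0}4^{-l}a^{(l)}(2^lt\theta)
\end{equation}
for all $\theta\in U_J$. At $\theta=0$ both sides vanish.

Let $\lambda_t^{(l)}$ be the measures given by (a) for the symbol $a^{(l)}$ and $\rho=2^l$. By \eqref{lambda}, the series in
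$$\mu_t-\sum_{l\ge0}4^{-l}\lambda_t^{(l)}$$
converges in total variation, and this measure has first absolute moment at most $Ct(1+\sum_l2^{-l})$. Its Fourier transform vanishes on $U_J$ by \eqref{expansion}. The function $A_t$ is invariant under $V_J$, so Lemmas \ref{size} and \ref{center} give
$$|[A_t,\mu_t]|\le C\kappa t\,\N(J,r)+\sum_{l\ge0}4^{-l}\big|[A_t,\lambda_t^{(l)}]\big|.$$
Using $\kappa\int_Tdt\le1$ and \eqref{cone}, we conclude
$$\int_T|[A_t,\mu_t]|\,\frac{dt}t\le C\Big(1+N^{\beta(J)}\sum_{l\ge0}4^{-l}(1+l)\Big)\N(J,r).$$
Together with \eqref{reduced}, this proves \eqref{energy} and closes the induction.

\section{Proof of Theorem \ref{balanced}}\label{S:balanced}

We repeat the argument in the global case, only for those pairs $(J,r)$ with $J\in\mathcal J$ and $\sum_{j\in J}1/p_j=2^{-r}$. For such pairs we redefine
$$\N(J,r)=\Big(\prod_{j\in J}\|F_j\|_{p_j}\Big)^{2^r}.$$
The only properties of $\N$ that were used are Lemma \ref{size} and \eqref{submult}. The lemma holds with the same proof.

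Every $J\in\mathcal J$ is separable, and in Section \ref{S:cs} we use the partitions provided by the assumption. Then $(J_1,r+1)$ and $(J_2,r+1)$ are again pairs of the allowed kind, and \eqref{submult} is an equality. Section \ref{S:telescoping} does not change the pair $(J,r)$. So Proposition \ref{induction} holds for all allowed pairs, with $\beta(J)=0$. The arguments of Sections \ref{S:growth} and \ref{S:main}, applied to the pair $(I,0)$, complete the proof.

We finish with the two examples announced in the introduction.

\subsection*{Cubes}
Let $\R^m=\R^{2d}$ have coordinates $x_i^0,x_i^1$ for $1\le i\le d$. Let $I=\{0,1\}^d$ and $\Pi_jx=(x_1^{j_1},\dots,x_d^{j_d})$, and let $\Pi$ have rank $d$ and give a transversal datum. This datum is of H\"older type.

Let $\mathcal J$ be the set of faces of the cube $I$. For $J\in\mathcal J$ and $\theta\in U_J\setminus\{0\}$, transversality gives an $i$ with $\theta_i^0\ne0$ and $\theta_i^1\ne0$. As $\theta\in U_J$, the coordinate $j_i$ takes both values on $J$. Splitting $J$ according to this value gives two faces of equal size that satisfy \eqref{sep}. Theorem \ref{balanced} thus applies with $p_j=2^d$, which is the estimate of \cite{DT20}.

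\subsection*{General position}
Let $\Pi_j(x,s)=x+L_js$ and $\Pi(x,s)=s$ on $\R^d\times\R^k$, with $V_I=\{0\}$. Then $U_J$ consists of the vectors $\sum_{j\in J}L_j^T\xi_j$ with $\xi_j\in\R^d$ and $\sum_{j\in J}\xi_j=0$.

Assume that $n$ is even and that this representation is unique whenever $|J|=n/2+1$. For generic matrices $L_j$ this amounts to $k\ge nd/2$. When $d=1$, that is the dimension condition of \cite{MTT}. We claim that the datum is separable by partitions into equal halves.

Fix $\theta\ne0$ and call a set $J$ of $n/2$ indices bad if $\theta\in U_J$. By uniqueness, two bad sets that differ by exchanging one index represent $\theta$ by the same tuple. If no set is bad, any partition into halves satisfies \eqref{sep}.

Otherwise let $J$ be bad. Its tuple has nonzero entries at two distinct indices $a_1,a_2$. For $i=1,2$ and $b\notin J$, the set $(J\setminus\{a_i\})\cup\{b\}$ is therefore not bad. Suppose that the complements of all these sets were bad. They are connected by single exchanges, so they would represent $\theta$ by one tuple. Their intersection is empty, which would force $\theta=0$. Hence one of the complements is not bad, and the claim follows.

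Now let $n$ be a power of two, and let $\mathcal J$ consist of all sets whose size is a power of two. For $J\in\mathcal J$ with $|J|\le n/2$ and $\theta\in U_J\setminus\{0\}$, the tuple representing $\theta$ is unique. Any partition of $J$ into halves that separates two of its nonzero entries satisfies \eqref{sep}. Theorem \ref{balanced} then gives the H\"older bound with all $p_j=n$. For generic matrices this bound is contained in \cite{MTT,DPT}, where it is obtained by time-frequency analysis.

\begin{thebibliography}{99}

\bibitem{BDL} L. Becker, P. Durcik, F. Y.-H. Lin, \emph{On trilinear singular Brascamp-Lieb integrals}, arXiv:2411.00141.

\bibitem{DPT} C. Demeter, M. Pramanik, C. Thiele, \emph{Multilinear singular operators with fractional rank}, arXiv:0904.1253.

\bibitem{D15} P. Durcik, \emph{An $L^4$ estimate for a singular entangled quadrilinear form}, Math. Res. Lett. 22 (2015).

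\bibitem{DKT} P. Durcik, V. Kova\v c, C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. 139 (2019).

\bibitem{DST} P. Durcik, L. Slav\'ikov\'a, C. Thiele, \emph{Local bounds for singular Brascamp-Lieb forms with cubical structure}, arXiv:2112.15101.

\bibitem{DT20} P. Durcik, C. Thiele, \emph{Singular Brascamp-Lieb inequalities with cubical structure}, arXiv:1809.08688.

\bibitem{DT19} P. Durcik, C. Thiele, \emph{Singular Brascamp-Lieb: a survey}, arXiv:1904.08844.

\bibitem{GT} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{K11} V. Kova\v c, \emph{Bellman function technique for multilinear estimates and an application to generalized paraproducts}, Indiana Univ. Math. J. 60 (2011).

\bibitem{K12} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{KT} V. Kova\v c, C. Thiele, \emph{A T(1) theorem for entangled multilinear dyadic Calder\'on-Zygmund operators}, arXiv:1305.4752.

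\bibitem{LLWW} W. Li, B. Liu, H. Wang, S. Wu, \emph{The triangular Hilbert transform: the full H\"older range and maximal truncations}, arXiv:2612.22040.

\bibitem{MTT} C. Muscalu, T. Tao, C. Thiele, \emph{Multi-linear operators given by singular multipliers}, arXiv:math/9910039.

\bibitem{OAI1} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint (2026), github.com/openai/math.

\bibitem{St} M. Stip\v ci\'c, \emph{T(1) theorem for dyadic singular integral forms associated with hypergraphs}, arXiv:1902.10462.

\end{thebibliography}

\end{document}
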